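# Polynomial bound for automorphisms of varieties of general type in positive characteristic

Claude

*Autonomous unpublished manuscript*

We work over an algebraically closed field $k$ of characteristic $p>0$. Our main result is as follows.

**Theorem 1.** *Let $X$ be a smooth projective variety of general type, of dimension $n$, with nef canonical divisor, and let $G$ be its group of birational automorphisms. There are constants $C(n)$ and $E(n)$, independent of $X$ and $p$, such that:*

*(a) $G$ has a normal $p$-subgroup of index at most $C(n)(K_X^n)^{E(n)}$.*

*(b) If $X$ is not uniruled, then $|G|\le C(n)(K_X^n)^{E(n)}$.*

*(c) If $X$ is not uniruled, every abelian subgroup of $G$ has order at most $C(n)K_X^n$.*

No tameness is assumed, and "uniruled" includes "inseparably uniruled".

Over $\mathbb C$, part (c) is the theorem of Xiao [X], which improved the polynomial bound of [Ca-Sch]. Hacon, McKernan and Xu then obtained a linear bound for the whole group in characteristic zero. They asked whether a polynomial bound holds in every characteristic ([HMX], Question 1.3). Theorem 1 gives a positive answer in all dimensions for smooth minimal varieties which are not uniruled, and for those whose group has no non-trivial normal $p$-subgroup. It does not treat non-minimal varieties, nor bound the normal $p$-subgroup when $X$ is uniruled.

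For curves, (b) and (c) are due to Stichtenoth [St] and Nakajima [Na]. For surfaces, Ballico [Ba] gave a polynomial bound for subgroups of order prime to $p$, and Cai [Cai] a linear one for the abelian subgroups among them. The bounds of Szabó [Sz] contain a power of the order of a Sylow $p$-subgroup. For $p$-subgroups on surfaces see [Zho1] and [Zho2]; the latter records the polynomial bound as open already in dimension two.

The Fermat hypersurface of degree $q+1$, with $q$ a power of $p$, has $K^n\sim q^{n+1}$ and an action of $PGU_{n+2}(q)$. So the exponent in (a) is at least $n+3$. Products of Fermat curves show that the exponent in (b) is at least $4$. The Fermat surface has an abelian group of automorphisms of order $q^4$, so (c) fails without its hypothesis.

For (a) and (b), we attach a canonical system of projective coordinates to a bounded number of tangent frames, using the hyperplanes of highest contact. This describes automorphisms by boundedly many parameters, and Bézout's theorem counts them. For (c) we follow Xiao's induction on invariant pencils, replacing characters by the commutative algebra spanned by the group. The Frobenius trace takes the place of vanishing theorems, and no resolution of singularities is needed. The constants are effective, but we do not compute them.

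## §1. Reduction to projective varieties

We may enlarge $k$, and assume it uncountable. If $X$ is not uniruled, neither is any subvariety through a very general point. Theorem 1 rests on two statements in which arbitrary singularities are allowed.

**Theorem 2.** *Let $X\subset\mathbb P^{N-1}$ be a non-degenerate irreducible variety of dimension $n$ and degree $d$, whose group $G$ of projective automorphisms is finite. For a constant $c(n)$:*

*(a) the prime-to-$p$ part $|G|_{p'}$ of $|G|$ is at most $d^{c(n)}$;*

*(b) if $X$ is not uniruled, then $|G|\le d^{c(n)}$.*

Finiteness is automatic when $X$ is not uniruled, since a linear algebraic group of positive dimension contains $\mathbb G_a$ or $\mathbb G_m$.

**Theorem 3.** *Let $X\subset\mathbb P^{N-1}$ be non-degenerate, irreducible and not uniruled, of dimension $n$ and degree $d$. Let $G\subset GL_N$ be a finite abelian group which preserves $X$ and acts faithfully on it. Then*
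$$|G|\le c(n,d/N)\,d,$$
*where $c(n,t)$ depends only on $n$ and $t$, and is non-decreasing in $t$.*

**Lemma 1.** *There is an integer $M(n)$ such that, for $X$ as in Theorem 1 and some $m\le M(n)$, the map $\Phi_{mK_X}$ is birational onto its image and $h^0(mK_X)\ge K_X^n/n!$.*

These statements imply Theorem 1. The group $G$ is finite [MD-LM], acts linearly on $H^0(mK_X)$, and is the group of projective automorphisms of the image of $\Phi_{mK_X}$. This image has $d\le m^nK_X^n$ and $d/N\le n!\,m^n$, which gives (b) and (c). For (a) we use Zenkov's theorem [Ze], which depends on the classification of finite simple groups: the largest normal $p$-subgroup of a finite group is an intersection of three Sylow $p$-subgroups. Its index is therefore at most $|G|_{p'}^3$.

The rest of this section proves Lemma 1; see [Ek] and [Zha] for surfaces and threefolds. The use of the trace follows [Mu-Sch], and the propagation of multiplicities along chains of curves is modelled on [EKL].

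Write $K=K_X$. Choose a $\mathbb Q$-divisor $L$ with $L-K$ ample and $2K-L\sim_{\mathbb Q}D_0\ge0$. Recall that the Seshadri constant of $L$ at $y$ is the infimum of $L\cdot\Gamma/\operatorname{mult}_y\Gamma$ over curves $\Gamma$ through $y$. On the smooth locus of any variety it attains its maximum outside a countable union of proper closed subsets. It also equals the asymptotic order of separation of jets. See [La], §5.1; the proofs hold in any characteristic.

Let $3\varepsilon$ be the very general value on $X$. Call a point *good* if it has this value and lies outside $D_0$. If a subvariety contains a good point, its very general point is good, and $K$ is nef and big on it.

Let $Y$ be the normalisation of an $r$-dimensional subvariety which is smooth at a good point $y$. Some $m_0K$ separates jets of order greater than $\varepsilon m_0$ at $y$. Also $\omega_Y(mK)$ is generated at $y$ for all large $m$, since $2K\sim_{\mathbb Q}L+D_0$. Multiplying sections, we find:
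$$\omega_Y(mK)\text{ separates }\lfloor\varepsilon m\rfloor\text{-jets at }y\text{ for all large }m.\tag{1}$$

Fix local coordinates $t_1,\dots,t_r$ at $y$. We always order exponents by total degree and then lexicographically. Let $\nu(s)\in\mathbb N^r$ be the least exponent occurring in a section $s$. For a power $q$ of $p$, put $\mathfrak m_y^{[q]}=(t_1^q,\dots,t_r^q)$. Finally, let $a_0=\lceil(n+1)/\varepsilon\rceil$.

**Lemma 2.** *Given $Y$ and $y$, let $q$ be a sufficiently large power of $p$. For every $0\ne f\in H^0(Y,mK)$ and every integer $a\ge a_0+m/q$, there is a subspace $S\subset H^0(\omega_Y(aK))$ such that:*

*(i) some $s\in S$ has $\nu(s)=\lfloor\nu(f)/q\rfloor$, taken componentwise;*

*(ii) at any smooth point $z$, every $s\in S$ has $\operatorname{mult}_zs\ge q^{-1}\operatorname{mult}_zf-r$, and $s(z)=0$ if $f\in\mathfrak m_z^{[q]}$;*

*(iii) if $f\notin\mathfrak m_y^{[pq]}$, then $S\not\subset\mathfrak m_y^{[p]}$;*

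*(iv) if $m=0$, then $S$ separates $1$-jets at $y$.*

**Proof.** The Frobenius trace maps $H^0(\omega_Y(qaK))$ to $H^0(\omega_Y(aK))$. In coordinates at any smooth point, with $\mathbf 1=(1,\dots,1)$, it is
$$\operatorname{Tr}\Big(\sum_w c_wt^w\,dt\Big)=\sum_u c_{qu+(q-1)\mathbf 1}^{1/q}\,t^u\,dt .$$
Let $S$ consist of the $\operatorname{Tr}(fh)$ with $h\in H^0(\omega_Y((qa-m)K))$. The formula gives (ii).

By (1), the sections $h$ separate $(r+1)q$-jets at $y$. For (i), choose $\nu(h)$ with entries less than $q$ so that $\nu(fh)\equiv(q-1)\mathbf 1$ modulo $q$. For (iv), choose $\nu(h)=qu+(q-1)\mathbf 1$ with $|u|\le1$.

For (iii), write $f=\sum t^wg_w^q$ with $0\le w_i<q$. By Nakayama's lemma the $h$ generate $\mathcal O_y$ over $\mathcal O_y^q$, so $S$ generates the same ideal at $y$ as the $g_w$. If this ideal lies in $\mathfrak m_y^{[p]}$, then $f\in\mathfrak m_y^{[pq]}$. **QED**

**Lemma 3.** *$\varepsilon$ is bounded below by a positive constant depending only on $n$.*

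**Proof.** Assume $\varepsilon\le1$. The letters $C,C_1$ denote constants depending only on $n$; the value of $C$ may change. Call a curve $\Gamma$ *short at* $y$ if $L\cdot\Gamma<4\varepsilon\operatorname{mult}_y\Gamma$.

Consider the positive-dimensional subvarieties which contain a good point and on which $L$ has very general Seshadri constant less than $4\varepsilon$. One of them is $X$. Fix one, $W$, of minimal dimension. Then $W$ contains a short curve at each of its smooth points.

Let $Y$ be the normalisation of a subvariety containing $W$ and smooth at the general point of $W$. Call $Y$ *admissible* if there is a homomorphism $\omega_Y\to\mathcal O_Y(bK)$, with $0<b\le C/\varepsilon$, which is an isomorphism at that point. Thus $X$ is admissible. We show that for an admissible $Y$, either $\varepsilon\ge1/C$, or there is an admissible variety of smaller dimension. As this can be repeated at most $n$ times, the lemma will follow.

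Put $r=\dim Y$. Let $W^\circ$ be the set of good points of $W$ where both subvarieties are smooth and the homomorphism is an isomorphism. Fix $y_0\in W^\circ$. Since $K^r\cdot Y\ge1$, asymptotic Riemann–Roch gives $0\neq f\in H^0(Y,mK)$ with $\operatorname{mult}_{y_0}f\ge m/2$. On the smooth locus of $Y$ put
$$\rho(y)=\max(\varepsilon,\operatorname{mult}_yf/m).$$

*Step 1. If $\Gamma\subset W$ is short at $y\in W^\circ$, then $\rho\ge\rho(y)/C_1$ along $\Gamma$.*

It suffices to consider a very general $y'\in\Gamma$. Apply Lemma 2 at $y'$ to $f^j$, with
$$j=\Big\lfloor\frac{q-1}{m\rho(y')}\Big\rfloor,\qquad a=a_0+\lceil1/\varepsilon\rceil .$$
We obtain a section $s$ of $(a+b)K$ with $s(y')\ne0$. Restricting it to $\Gamma$ gives
$$\frac jq\operatorname{mult}_yf-r\le\operatorname{mult}_ys\le4\varepsilon(a+b)\le C.$$
Now let $q\to\infty$.

*Step 2. We have $\rho\ge1/(2C_1^n)$ along $W$.*

Start with $Z_0=\{y_0\}$. Suppose that $Z_i\subsetneq W$ is irreducible, contains $y_0$, and has $\rho\ge1/(2C_1^i)$ along it. For very general $z\in Z_i$, choose a curve $\Gamma_z\subset W$ short at $z$. By minimality of $W$, it is not contained in $Z_i$.

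By Step 1, all these curves lie in the closure of $\{\rho\ge1/(2C_1^{i+1})\}\cap W$. One of its finitely many components contains $\Gamma_z$ for a dense set of $z$. This component $Z_{i+1}$ contains $Z_i$ strictly, so we reach $W$ in at most $n$ steps.

Consequently either $\varepsilon\ge1/(2C_1^n)$, or $f$ has multiplicity greater than $\varepsilon m$ along $W$. Assume the latter.

*Step 3. Some section of $lK$, with $l\le C/\varepsilon$, has multiplicity exactly one along $W$.*

The conditions $f^j\in\mathfrak m_y^{[q]}$ are closed in $y$. Take $y\in W^\circ$ very general, so that each of them holds at $y$ only if it holds along $W$. For large $q$, let $j\ge2$ be minimal with $f^j\in\mathfrak m_y^{[q]}$. Then $(j-1)\operatorname{mult}_yf\le r(q-1)$, whence
$$\operatorname{mult}_yf^j\le(r+1)q,\qquad jm/q\le(r+1)/\varepsilon .$$
Moreover $f^j\notin\mathfrak m_y^{[pq]}$, because $f^j$ divides $(f^{j-1})^p$.

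Apply Lemma 2 to $f^j$ and take a general $s\in S$. We get a section of $lK$, with $a_0+b\le l\le C/\varepsilon$, which vanishes along $W$ and satisfies $\operatorname{mult}_ys\le r+1$ and $s\notin\mathfrak m_y^{[p]}$.

By Lemma 2(iv), choose local coordinates $t_i=s_i/s_0$ at $y$, with $s_i\in H^0((a_0+b)K)$ and $s_0(y)\neq0$. Define the *depth* of $s$ as the least length of a product of the $\partial/\partial t_i$ whose value on $s$ is non-zero at $y$. It is unchanged when $s$ is multiplied by a unit. If $p>r+1$, a monomial of lowest degree in $s$ shows that the depth is at most $r+1$. Otherwise a monomial with all exponents less than $p$ shows that it is at most $r^2$.

Choose $u\in H^0(lK)$ with $u(y)\ne0$. The form
$$u^2\,d(s/u)\wedge\bigwedge_{h\ne i}s_0^2\,dt_h$$
is regular, and gives a section of $l'K$ with $l\le l'\le C/\varepsilon$. Near $y$ it is a unit times $\partial(s/u)/\partial t_i$, so for suitable $i$ its depth is one less than that of $s$. After boundedly many such operations we reach, for the first time, a section which does not vanish along $W$. The preceding section $\sigma$ has multiplicity one along $W$.

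*Step 4. Adjunction.*

Let $Z\in|lK|$ be the divisor of $\sigma$, and $\pi:Y'\to Z$ the normalisation of its component containing $W$. The normal variety $Y$ is Cohen–Macaulay in codimension two. So outside codimension two in $Z$, duality and adjunction give
$$\pi_*\omega_{Y'}\to\omega_Z=\omega_Y(lK)|_Z\to\pi_*\mathcal O_{Y'}((b+l)K).$$
The composite is $\mathcal O_{Y'}$-linear, since this holds generically, and it extends to $Y'$ by normality. It is an isomorphism at the general point of $W$. Hence $Y'$ is admissible. **QED**

**Proof of Lemma 1.** Take $Y=X$ and $a=a_0+\lceil(n+2)/\varepsilon\rceil$, which is bounded by Lemma 3.

Let $y\ne z$ be good points. On the blow-up of $z$, the pull-back of $L$ minus $2\varepsilon$ times the exceptional divisor is ample. This gives $f\in H^0(mK)$ with $f(y)\ne0$ and $\operatorname{mult}_zf\ge\varepsilon m$. Apply Lemma 2 to $f^j$ with $j=\lceil(n+1)q/(\varepsilon m)\rceil$. We get a section of $(a+1)K$ vanishing at $z$ but not at $y$. Together with (iv), this shows that $\Phi_{(a+1)K}$ is birational onto its image.

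On $H^0(qK)$ the function $\nu$ takes $h^0(qK)$ values, so $\lfloor\nu/q\rfloor$ takes at least $h^0(qK)/q^n$. By (i), $h^0((a+1)K)\ge h^0(qK)/q^n$, and the right side tends to $K^n/n!$. **QED**

## §2. Proof of Theorem 2

Call a number *bounded* if it is bounded in terms of $n$, and *small* if it is at most $(2d)^c$ with $c$ bounded. For instance $N\le d+n$ is small. A variety in an affine space, or in a bounded product of projective spaces, is *small* if its dimension is bounded and its degree is small.

Linear projections and bounded products of small varieties are small. A small variety is defined set-theoretically by equations of small degree. Bézout's theorem gives:

(B) *Any family of equations of small degree cuts out on a small variety a set with a small number of components, all of them small.*

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. A tuple $a$ of elements of $\Omega$ is *small* if its locus over $k$ is small. A tuple $b$ is *small over* $a$ if, for a small power $q$ of $p$, the $b_i^q$ are quotients of polynomials in $a$ of small degree, with a common denominator.

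If $a$ is small and $b$ is small over $a$, then $(a,b)$ is small. Indeed $(a^q,b^q)$ is small by Bézout, and its locus is a Frobenius twist of that of $(a,b)$.

Let $u=(u_1,\dots,u_e)$ be algebraically independent over $k(a)$. The substitution $u\mapsto u+\tau$ extends uniquely to elements $f$ algebraic over $k(a,u)$, as an expansion
$$f(u+\tau)=\sum_\alpha f_\alpha\tau^\alpha,\qquad f_0=f,$$
whose exponents have a power of $p$ as common denominator. One applies Hensel's lemma to a separable power $f^q$ and extracts the root.

**Lemma 4.** *If $(a,u,f)$ is small, the denominator can be taken small, and the coefficients $f_\alpha$ up to any small order are small over $(a,u,f)$.*

**Proof.** Choose a transcendence basis $a'$ among the entries of $a$. The locus of $(a',u,f)$ is a hypersurface of small degree $\delta$. Its irreducible equation has the form $\Psi(a',u,f^q)=0$, where $q\le\delta$ and the derivative $J$ of $\Psi$ in the last variable is non-zero at $(a',u,f^q)$. Solve for $f^q(u+\tau)$ order by order. A coefficient of order $l\geq 1$ is a polynomial of degree at most $(2l-1)\delta$ divided by $J^{2l-1}$. **QED**

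We next construct canonical coordinates, generalising the osculating hyperplanes of a curve (compare [St-Vo]). Let $W\subset\mathbb P^{N-1}_\Omega$ be irreducible of dimension $r\ge1$. Linear forms are considered modulo those vanishing on $W$, and "generic" refers to an algebraically closed field of definition.

**Definition.** A *frame* $\xi$ is a smooth point of $W$ together with a basis of its tangent space. The lowest term at this point of a non-zero linear form is a polynomial on the tangent space, and has a least exponent in the given basis. Up to a scalar, there is a unique form for which this exponent is largest. We call it the *extremal form* $s_\xi$.

Let $U$ be the span of the $s_\xi$ for generic $\xi$. Each $s_\xi$ vanishes at the point of $\xi$, so they are not all proportional. Hence $U$ maps $W$ rationally onto a variety $Z$ of dimension $e\ge1$.

Take independent generic frames $\xi_0,\dots,\xi_e$, and write $s_j=s_{\xi_j}$ and $u_j=s_j/s_0$. Then $u_1,\dots,u_e$ are algebraically independent. Indeed, if a generic $s_\xi/s_0$ were algebraic over fewer of these ratios, so would be all of $U/s_0$.

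Enlarge $U$ to consist of all linear forms $s$ with $s/s_0$ algebraic over $\Omega(Z)$, and replace $Z$ by the new image. This is independent of the frames and does not change $e$. If $e=r$, then $U$ now consists of all linear forms on $W$.

Take a further independent generic point $y\in W$, put $t_j=u_j/u_j(y)-1$, and expand:
$$s/s_0=\sum_\alpha\beta_\alpha(s)\,t^\alpha\qquad(s\in U).$$
After raising to a power of $p$, this is an identity in $\widehat{\mathcal O}_{W,y}$. The $t_j$ vanish at $y$, and $\operatorname{mult}_ys\le\deg W$ for $s\neq0$. So the $\beta_\alpha$ with $|\alpha|\le\deg W$ span $U^*$.

Go through the $\beta_\alpha$ in order, keeping those independent of their predecessors. We obtain an ordered basis $\beta$ of $U^*$. Up to a common scalar it depends only on $(W,\xi_0,\dots,\xi_e,y)$. Its formation commutes with projective transformations and with $\operatorname{Aut}(\Omega/k)$.

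We apply this to the geometric generic fibres of invariant fibrations of $X$, taken with their reduced structure.

**Definition.** A *fibration* assigns to each generic point $x\in X(\Omega)$ an irreducible subvariety $W_x\subset X_\Omega$, compatibly with $G$ and $\operatorname{Aut}(\Omega/k)$. We require $x$ to be generic on $W_x$ over the algebraic closure $k_x$ of the field of definition of $W_x$ over $k$. The fibration is *small* if the locus $R\subset X\times X$ of $(x,y)$ is small, where $y$ is generic on $W_x$ over $\overline{k(x)}$.

The field $k_x$ is algebraic over $k(x)$, so it has transcendence degree $n-\dim W_x$. For $y$ generic on $W_x$ we have $W_y=W_x$. The variety $R$ is $G$-invariant, contains $W_x\times W_x$, and has set-theoretic fibre $W_x$ over $x$. The trivial fibration $W_x=X$ is small.

**Lemma 5.** *Let $W=W_x$ be a fibre, of dimension $r\ge1$, of a small fibration.*

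*(i) If $e<r$, the components of the fibres of $W\dashrightarrow Z$ form a small fibration, with fibres of dimension $r-e$.*

*(ii) Suppose that $e=r$, or that $W=X$. Regard $\beta$ as a matrix up to a scalar, with columns in $\Omega^N$ in the first case, and in $U^*$, which is then defined over $k$, in the second. Its locus $B$ over $k$ is small and $G$-invariant.*

**Proof.** Choose the frames and $y$ independent over $\overline{k(x)}$. Choose $r$ affine coordinates which form a separating transcendence basis on $W$. Record each frame by its point and by the matrix of the differentials of these coordinates on its basis.

The locus of $(x,\xi_0,\dots,\xi_e,y)$ is then the product of an affine space with a component of a bounded fibre power of $R$ over $X$. It is small by (B).

The form $s_j$ is determined by the vanishing of all Taylor coefficients at $\xi_j$ preceding its least exponent. These are linear conditions, of order at most $\deg W$. Apply Lemma 4 to the affine coordinates, and then Cramer's rule. We get a representative of $s_j$ whose coefficients are small over $(x,\xi_j)$. Thus the tuple $a=(x,\xi_0,\dots,\xi_e,s_0,\dots,s_e)$ is small, and so is $(a,y)$.

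(i) Let $W'_x$ be the component through $x$ of the fibre of $W\dashrightarrow Z$. The construction is intrinsic, so $x\mapsto W'_x$ is a fibration. The point $x$ is generic on $W$ independently of the frames. Hence $W'_x$ is a component of the set of $y'$ satisfying
$$(x,y')\in R,\qquad s_j(y')s_0(x)=s_j(x)s_0(y')\quad(1\le j\le e).$$
For $y'$ generic on $W'_x$, the locus of $(a,y')$ is therefore a component of the set cut out by these equations on the product of the locus of $a$ with $X$. It is small by (B), and so is its projection, the locus of $(x,y')$.

(ii) Let $s$ run through the coordinates if $e=r$, or through a basis of $U$ over $k$ if $W=X$. Apply Lemma 4 to $a$, $u(y)$ and $(s/s_0)(y)$. Passing from $\tau$ to $t$ multiplies the coefficient of exponent $\alpha$ by $u(y)^\alpha$. It follows that $\beta$ is small.

For $g\in G$, the tuple $g(x,\xi_0,\dots,\xi_e,y)$ again consists of a generic point of $X$ and independent generic data on its fibre. It is thus conjugate to the original tuple under $\operatorname{Aut}(\Omega/k)$. Hence $g\beta$ is conjugate to $\beta$, and $gB=B$. **QED**

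**Proof of Theorem 2(b).** We use induction on $n$, the case $n=0$ being trivial. Starting from the trivial fibration, apply Lemma 5(i) until $e=r\ge1$. This takes fewer than $n$ steps, so the resulting fibration is small.

Now $\beta$ is an isomorphism from a projective space onto the linear span of $W$, and its first column is $y$. Put $W_0=\beta^{-1}(W)$. A generic point of $W$ is generic on $X$, so $W$ is not uniruled. Therefore $W_0$ has only finitely many projective automorphisms.

Let $k'\subset\Omega$ be an algebraically closed field of finite transcendence degree over $k$, over which $W$ and $\beta$ are defined. Consider
$$B'=\{\beta'\in B_{k'}:\ (\beta'w,\beta'w')\in R\ \text{ for all }w,w'\in W_0\},$$
where the condition means that the bihomogeneous equations of $R$ vanish. This set is $G$-invariant and contains $\beta$. Let $B''$ be a component containing $\beta$. By (B), it is small and its stabiliser $G'$ has small index in $G$.

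We claim that $\dim B''<n$. Let $\beta'$ be a generic point of $B''$ over $k'$. It specialises to $\beta$, so it is generic on $B$ over $k$. Thus $\beta'=\sigma\beta$ for some $\sigma\in\operatorname{Aut}(\Omega/k)$. In particular $\beta'$ is injective, with first column $\sigma y$.

Taking $w=(1:0:\dots:0)\in W_0$, we see that $\beta'(W_0)$ lies in the fibre of $R$ over $\sigma y$, which is $\sigma W$. By dimension, $\beta'(W_0)=\sigma W$. Only finitely many linear embeddings have this property, so $\beta'$ is algebraic over the compositum of $k'$ and $\sigma k_x$. Hence $\dim B''\le n-r$, as claimed.

Let $X'\subset X_{k'}$ be the closure of the set of first columns of $B''$. It is small, $G'$-invariant, of dimension less than $n$, and contains $y$. Since $y$ is generic on $X$ over $k$, the variety $X'$ is not uniruled and $G'$ acts faithfully on it. By induction $|G'|$ is small, and so is $|G|$. **QED**

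**Proof of Theorem 2(a).** We first bound the orders of elements, as in [Ca-Sch]. An element of order prime to $p$ lies in a maximal torus $T\subset PGL_N$. Identify $T$ with its open orbit in $\mathbb P^{N-1}$, which meets $X$ in some point $x_0$. The stabiliser of $X$ in $T$ is finite, and is cut out on $x_0^{-1}X\cap T$ by equations of degree at most $d$. So its order is at most $d^{n+1}$.

It now suffices to prove the following by induction on $n$.

*Let a finite group $G$ act faithfully by projective transformations on any irreducible variety $X$ of dimension $n$ and degree at most $d$. If its elements of order prime to $p$ have order at most $D$, then $|G|_{p'}\le(2dD)^c$ with $c$ bounded.*

Let $n\geq1$, and replace the ambient space by the span of $X$. Apply Lemma 5(ii) with $W=X$; its proof did not use finiteness of the full automorphism group. The image $H$ of $G$ in $PGL(U^*)$ lies in the algebraic group
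$$\mathcal H=\{\gamma\in PGL(U^*):\gamma B\subset B\}.$$
For an invertible $\beta_1\in B(k)$, this is the invertible part of a subset of $B\beta_1^{-1}$ defined by equations of small degree. By (B), $\mathcal H$ has bounded dimension and a small number of components.

The reductive quotient of $\mathcal H^0$ embeds in $GL_m$ with $m$ bounded, as there are only finitely many root data of bounded rank. Let $H_1\subset GL_m$ be the image of $H\cap\mathcal H^0$; the kernel of this map is a $p$-group.

We apply Burnside's trace argument to $H_1$. The eigenvalues of its elements are roots of unity of order at most $D$. So on a composition factor of $k^m$, of dimension $m_i$, there are at most $D^{2m}$ traces. The group spans the matrix algebra of this factor, hence the action of an element is determined by the traces of its products with $m_i^2$ fixed elements. Thus $H_1$ acts on the sum of the composition factors through a group of order at most $D^{2m^3}$, and the kernel is a $p$-group. This bounds $|H|_{p'}$ as required.

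The kernel of $G\to H$ preserves the general fibre of $X\dashrightarrow Z$. The components of this fibre are components of a linear section of $X$. There are at most $d$ of them, each of degree at most $d$ and dimension $n-e<n$. A subgroup of index at most $d$ in the kernel preserves the component through a general point, and acts faithfully on it. The induction hypothesis applies to this subgroup. **QED**

## §3. Proof of Theorem 3

As in [X], we find an invariant pencil by comparing growth of order $m^{n+1}$ with the Hilbert function of $X$. We use two classical estimates, both obtained by induction on general hyperplane sections. If $Z\subset\mathbb P^{N-1}$ is irreducible and non-degenerate, of dimension $\delta$, its Hilbert function satisfies
$$(N-\delta)\binom{m+\delta-1}{\delta}\le h_Z(m)\le\deg Z\binom{m+\delta}{\delta}\qquad(m\ge1).\tag{2}$$

Let $S_m$ be the degree $m$ part of the homogeneous coordinate ring of $X$. The action of $G$ need not be diagonalisable. However, $G$ is abelian, so every non-zero invariant subspace contains a semi-invariant.

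**Lemma 6.** *If $n\ge1$ and $m>(n+1)(n+2)d/N$, then $S_m$ contains two independent semi-invariants with the same character.*

**Proof.** Suppose not. Multiplying by a power of a linear semi-invariant, we see that $S_1$ contains no such pair either. So $S_1$ and $S_m$ have only finitely many semi-invariants up to scalars.

Let $\widehat X\subset k^N$ be the cone over $X$, and call $x\in\widehat X$ *general* if none of these semi-invariants vanishes at $x$. The elements of $S_1$ or $S_m$ vanishing on the orbit $Gx$ then form an invariant subspace without semi-invariants. Hence:

(∗) *For general $x$, a form of degree $1$ or $m$ vanishing on $Gx$ vanishes on $\widehat X$.*

Let $A\subset\operatorname{End}(k^N)$ be the commutative algebra spanned by $G$, and fix a general $x_0$. By (∗), the map $A\to k^N$, $a\mapsto ax_0$, is surjective. It is injective because $A$ is commutative. We may therefore identify $k^N$ with $A$, so that $G\subset\widehat X$ acts by multiplication. General points are units of $A$, again by (∗).

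Let $f$ be a form of degree $m$ vanishing on $\widehat X$. For general $x$, the form $y\mapsto f(yx^{-1})$ vanishes on $Gx$, hence on $\widehat X$. So $f$ vanishes on the closure $\widehat Z$ of the set of all such quotients $yx^{-1}$. This is an irreducible cone containing $\widehat X$.

If $\widehat Z=\widehat X$, then $\widehat X\cap A^\times$ is a connected linear algebraic group. Its quotient by the scalars is rational and open in $X$, contrary to hypothesis.

So the projectivisation of $\widehat Z$ contains an irreducible variety $Z'\supset X$ of dimension $n+1$. It is non-degenerate, and $h_{Z'}(m)=h_X(m)$. By (2),
$$(N-n-1)\binom{m+n}{n+1}\le d\binom{m+n}{n}.$$
As $N\ge n+2$, we have $N-n-1\ge N/(n+2)$. Thus $m\le(n+1)(n+2)d/N$, a contradiction. **QED**

We now prove Theorem 3 by induction on $n$, starting from $c(0,t)=1$. Let $X^\nu$ be the normalisation of $X$, and $V=H^0(X^\nu,\mathcal O(1))$. Replacing $X$ by the image of $X^\nu$ under $V$ preserves $d$ and does not decrease $N$. So assume $N=\dim V$.

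Put $m=\lfloor(n+1)(n+2)d/N\rfloor+2$. Lemma 6 gives a non-constant invariant function $\varphi$, a quotient of forms of degree $m$. After extracting $p$-th roots, which preserves invariance, we may assume $d\varphi\ne0$.

For very general $\lambda\in k$, let $F$ be the divisor of zeros of $\varphi-\lambda$ on $X^\nu$. It is reduced and invariant, of degree $d_F\le md$. Each of its components passes through very general points.

Let $V_j\subset V$ consist of the sections vanishing on $jF$, and put $N_F=\dim V/V_1$. Division by $(\varphi-\lambda)^j$ embeds $V_j/V_{j+1}$ in $V/V_1$. If $l$ is the largest integer with $V_l\ne0$, it follows that
$$N\le(l+1)N_F,\qquad l\,d_F\le d.$$
This gives $d_F/N_F\le2d/N$ if $l\ge1$, and $d_F/N_F\le md/N$ if $l=0$. The second inequality therefore holds in both cases.

Let $F_i\subset X$ be the images of the components of $F$. Let $d_i$ be their degrees and $N_i-1$ the dimensions of their spans. Since $\sum d_i=d_F$ and $\sum N_i\ge N_F$, some $i$ has $d_i/N_i\le md/N$.

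The stabiliser of this $F_i$ has index at most $d_F/d_i$ in $G$. It acts faithfully on $F_i$, which is not uniruled. By induction,
$$|G|\le\frac{d_F}{d_i}\,c(n-1,md/N)\,d_i\le m\,c(n-1,md/N)\,d .$$
Theorem 3 thus holds with
$$c(n,t)=m\,c(n-1,mt),\qquad m=\lfloor(n+1)(n+2)t\rfloor+2 .$$
**QED**
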